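\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{definition}[theo]{Definition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theo]{Example}
\newtheorem{remark}[theo]{Remark}

\def\N{{\mathbb N}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cK{{\mathcal K}}

\numberwithin{equation}{section}

\begin{document}

\title[Khinchin's conjecture and slow growth]{Khinchin's conjecture for
sequences of slow growth and for multiplicative semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly an increasing sequence can grow if it satisfies
Khinchin's conjecture on strong uniform distribution. Unless
$\lambda_k\geq\exp(k^c)$ for some $c>0$ and all large $k$, there are open
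subsets of the circle of arbitrarily small measure which the sequence
$(\lambda_kx)$ visits with upper frequency one for every real $x$.
Marstrand's examples show that this threshold is optimal. It follows that a
multiplicative semigroup of integers satisfies the conjecture if and only if it
has finite rank. This answers for sets and for bounded functions a question of
Nair which Quas and Wierdl answered for integrable functions.
\end{abstract}
\maketitle

Khinchin conjectured in 1923 \cite{Kh} that, for every measurable subset $E$
of the circle $\T=\R/\Z$ and almost every $x$, the sequence $x,2x,3x,\dots$
visits $E$ with frequency equal to the measure $|E|$. The question makes sense
for any sequence $\lambda=(\lambda_k)$ of multipliers. We say that $\lambda$
\emph{satisfies Khinchin's conjecture} if the averages
$$
M_Kf(x):=\frac1K\sum_{k=1}^K f(\lambda_kx)
$$
converge almost everywhere to $\int_\T f$ whenever $f=1_E$ for a measurable set
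$E$. The powers of an integer greater than one have this property, by the
theorem of Raikov and Riesz \cite{Ra, Ri}. Marstrand \cite{Ma} disproved the
original conjecture in 1970, and a second proof was given by Bourgain
\cite{Bo1}. Marstrand also found a class of good sequences, namely the
increasing enumerations of the semigroups generated by finitely many pairwise
coprime integers. With $d$ generators such a sequence grows like
$\exp(ck^{1/d})$.

These examples raise two questions. Can a good increasing sequence be denser
than all of Marstrand's? In particular, can a semigroup with infinitely many
independent generators be good, if the generators are sufficiently sparse?

The second question goes back to Nair \cite{Na}, who extended Marstrand's
positive result to integrable functions. Quas and Wierdl \cite{QW} answered it
for $L^1$: the averages along a multiplicative semigroup converge for all
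integrable $f$ if and only if the semigroup is contained in a finitely
generated one. A counterexample in $L^1$ does not decide what happens for sets.
Indeed, when the dimension tends to infinity the two problems can have
different answers. The maximal operators over centred cubes in $\R^d$ have
unbounded weak type $(1,1)$ constants \cite{Al}, and yet they are uniformly
bounded on $L^p$ for each $p>1$ \cite{Bo2}. As far as we know, both questions
have remained open for sets and for bounded functions, the setting in which
Khinchin and Marstrand worked.

Here we show that the answer to both is negative. Let $\lambda$ be a
non-decreasing sequence of real numbers tending to infinity, and suppose that
$$
\liminf_{k\to\infty}\frac{\log\log\lambda_k}{\log k}=0.
$$
We prove in Theorem~\ref{main} that there are open sets $E$ of arbitrarily
small measure with $\limsup_K M_K1_E(x)=1$ for \emph{every} $x$, and that for a
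generic measurable set the averages oscillate between $0$ and $1$ almost
everywhere. No regularity or arithmetic structure is assumed, the $\lambda_k$
need not be integers, and the sequence need only be dense along a subsequence
of scales. Marstrand's examples show that the hypothesis cannot be weakened.
For semigroups we obtain a complete dichotomy, see
Theorem~\ref{semigroups}.

Our approach is to compare the averages $M_K$ with averages of translations of
the line by $\log\lambda_k$. The logarithm was used in this way for
$\lambda_k=k$ by Quas and Wierdl \cite{QW}. The mechanism of divergence on the
line is the failure of the cone condition for moving averages, due to Bellow,
Jones and Rosenblatt \cite{BJR}, and slowly growing times in the ergodic
theorem are studied in \cite{JW, LM}. What we add is a counting argument which
shows that a bound on the growth alone makes the cone condition fail, together
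with a transference which needs no invariant measure and so applies to real
multipliers.

The paper is organised as follows: in section $1$ we attach a dimension to
$\lambda$, and show that a large dimension forces the logarithms to accumulate
in many different intervals of a common length. In section $2$ we construct
functions on which a given finite set of dilations acts, outside a small set,
by adding logarithms. The main theorem is proved in section $3$. Section $4$
treats multiplicative semigroups, convergence along subsequences, and the power
maps of compact connected abelian groups.

\section{The windows of a sequence $\lambda$}\label{windows}

Throughout, $\lambda=(\lambda_k)_{k\geq1}$ is a sequence of real numbers with
$1\leq\lambda_1\leq\lambda_2\leq\cdots$ and $\lambda_k\to\infty$. We define its
\emph{dimension} to be
\begin{equation}
\dim\lambda:=\limsup_{k\to\infty}\frac{\log k}{\log\log\lambda_k}
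=\limsup_{N\to\infty}\frac{\log\#\{k\mid\lambda_k\leq N\}}{\log\log N}.
\label{def_of_dim}
\end{equation}
Thus $\dim\lambda$ is finite precisely when $\lambda_k\geq\exp(k^c)$ for some
$c>0$ and all large $k$.

\begin{definition}\label{def_of_system}
Let $R,J\geq2$ be integers. Positive integers $K_1,\dots,K_J$ form an
\emph{$(R,J)$-system} for $\lambda$ if there are a number $l>0$ and distinct
integers $a_1,\dots,a_J$ such that, for each $i$, the inequalities
\begin{equation}
a_il\leq\log\lambda_k<(a_i+2)l
\label{window}
\end{equation}
hold for at least $(1-1/R)K_i$ of the indices $k\leq K_i$.
\end{definition}

We think of the intervals in (\ref{window}) as windows. It is essential that
they all have the same length.

\begin{prop}\label{many_windows}
If $\dim\lambda>2J\log_2R$, then $\lambda$ has $(R,J)$-systems with
$\min_iK_i$ arbitrarily large.
\end{prop}

\begin{proof}
Fix $j_0\geq1$, and suppose that there is no $(R,J)$-system with
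$\min_iK_i\geq R^{j_0}$. For $j\geq j_0$ put
$$
\tau_j:=\log\lambda_{R^j}\quad\text{and}\quad g_j:=\tau_{j+1}-\tau_j,
$$
and for each integer $m\geq0$ let
$$
P_m:=\{\lfloor\tau_j/2^m\rfloor\mid j\geq j_0,\ g_j\leq2^m\}.
$$
If $g_j\leq2^m$ and $a=\lfloor\tau_j/2^m\rfloor$, then
$a2^m\leq\log\lambda_k<(a+2)2^m$ for all $k$ with $R^j\leq k\leq R^{j+1}$.
These are at least $(1-1/R)R^{j+1}$ indices. Hence $J$ distinct elements of
$P_m$ would give an $(R,J)$-system with $l=2^m$ and with each $K_i$ of the form
$R^{j+1}$. We conclude that
\begin{equation}
\#P_m<J\quad\text{for all }m\geq0.
\label{few_windows}
\end{equation}

We now count the indices $j\geq j_0$ according to the size of $g_j$. Since
$P_0$ is finite and $\tau_j\to\infty$, the number $c$ of indices with
$g_j\leq1$ is finite. Let $m\geq1$, and consider the indices with
$2^{m-1}<g_j\leq2^m$. If $j<j'$ are two of them, then
$\tau_{j'}\geq\tau_{j+1}>\tau_j+2^{m-1}$. So at most two of the corresponding
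points $\tau_j$ lie in any one interval $[a2^m,(a+1)2^m)$, and by
(\ref{few_windows}) there are at most $2J$ such indices. Therefore
\begin{equation}
\#\{j\geq j_0\mid g_j\leq2^m\}\leq c+2Jm\quad\text{for all }m\geq0.
\label{count_gaps}
\end{equation}

Take $j>j_0$ with $\tau_j\geq1$. Every index $i$ with $j_0\leq i<j$ satisfies
$g_i\leq\tau_{i+1}\leq\tau_j$, so (\ref{count_gaps}) with
$m=\lceil\log_2\tau_j\rceil$ gives
$$
j\leq j_0+c+2J(1+\log_2\tau_j).
$$
If $R^j\leq k<R^{j+1}$, then $\tau_j\leq\log\lambda_k$, and it follows that
$$
\log k\leq(j+1)\log R\leq C+2J(\log_2R)\log\log\lambda_k
$$
with $C$ independent of $k$. Thus $\dim\lambda\leq2J\log_2R$, contrary to the
hypothesis.
\end{proof}

Many windows of the same length allow a thin subset of the line to capture one
of them from every starting point. The covering in the next proof is the
standard probabilistic form of an argument of Lorentz \cite{Lo}.

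\begin{lemma}\label{thin_set}
Suppose that $K_1,\dots,K_J$ form an $(R,J)$-system for $\lambda$. Then there
is a periodic Borel set $V\subset\R$ of density at most $3(1+\log J)/J$ with
the following property: for every $y\in\R$ there is an $i$ such that
\begin{equation}
\#\{k\leq K_i\mid y+\log\lambda_k\in V\}\geq(1-1/R)K_i.
\label{captured}
\end{equation}
\end{lemma}

\begin{proof}
Let $l$ and $a_1,\dots,a_J$ be as in Definition~\ref{def_of_system}, and choose
an integer $q$ so large that the $a_i$ are distinct modulo $q$. Form a random
subset $W_0$ of $\Z/q\Z$ by including each residue independently with
probability $p=(\log J)/J$. A given residue $b$ has $b+a_i\notin W_0$ for all
$i$ with probability $(1-p)^J\leq1/J$. For each such $b$ we adjoin $b+a_1$ to
$W_0$. The expected size of the resulting set is at most $q(1+\log J)/J$. Hence
there is a set $W\subset\Z/q\Z$ of at most this size which meets
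$\{b+a_1,\dots,b+a_J\}$ for every $b$.

Let $V$ be the union of the intervals $[wl,(w+3)l)$ over the integers $w$ whose
residue lies in $W$. Then $V$ has period $ql$ and density at most $3\#W/q$.
Given $y$, put $b=\lfloor y/l\rfloor$ and choose $i$ such that the residue of
$b+a_i$ lies in $W$. Whenever (\ref{window}) holds we have
$$
(b+a_i)l\leq y+\log\lambda_k<(b+a_i+3)l,
$$
which proves (\ref{captured}).
\end{proof}

\section{Approximate eigenfunctions of a free action}

\subsection{Preliminaries}
Let $P$ be a submonoid of a group, with identity $e$. We say that $P$ \emph{has
F\o lner sets} if, for every finite $D\subset P$ and every $\varepsilon>0$,
there is a non-empty finite set $F\subset P$ such that
$$
\#(Fg\,\triangle\,F)\leq\varepsilon\,\#F\quad\text{for all }g\in D.
$$
We need two examples. The first is the multiplicative monoid $\N^*$ of positive
integers. There we can take for $F$ the set of divisors of a high power of the
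product of the elements of $D$. The second is the group of affine maps
$x\mapsto ax+b$ of $\R$ with $a>0$. This group is solvable, hence amenable as a
discrete group, and every amenable discrete group has F\o lner sets by
F\o lner's theorem \cite{Fo}.

Suppose that $P$ acts on the left on a separable metric space $X$ by Borel
maps, and that $\mu$ is a finite Borel measure on $X$. We call the action
\emph{$\mu$-free} if $\mu\{x\mid gx=hx\}=0$ whenever $g\neq h$. The measure is
not assumed to be invariant, or even quasi-invariant.

\subsection{The construction}
The next proposition is a form of the Rokhlin lemma, and for non-singular
actions of countable groups it also follows from the theorem of Connes, Feldman
and Weiss \cite{CFW}. We give a direct proof by the familiar device of
selecting the first element in a random order, cf.\ \cite{Br}.

\begin{prop}\label{eigenfunction}
Suppose that $P$ has F\o lner sets and acts $\mu$-freely on $X$, and let
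$\chi:P\to(\R,+)$ be a homomorphism. For every finite $D\subset P$ and every
$\eta>0$ there are a Borel function $\phi:X\to\R$ and a Borel set $B\subset X$
with $\mu(B)<\eta$ such that
\begin{equation}
\phi(gx)=\phi(x)+\chi(g)\quad\text{for all }g\in D\text{ and }x\in X\setminus B.
\label{eigen}
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\mu(X)=1$ and $e\in D$. For a finite set $F\subset P$ put
$$
F^-:=\bigcap_{g\in D}Fg\quad\text{and}\quad F^+:=\bigcup_{g\in D}Fg.
$$
Since $F^+\setminus F^-$ is contained in the union of the sets
$Fg\,\triangle\,F$, we can choose a non-empty $F$ with
$\#F^-\geq(1-\eta/2)\#F^+$.

For almost every $x$ the points $hx$, $h\in F^+$, are distinct. The finite
partitions generated by the initial segments of a countable base for $X$
increase and separate points. Hence there are a finite Borel partition
$\mathcal P$ of $X$ and a Borel set $X_0$ with $\mu(X_0)>1-\eta/2$ such that,
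for $x\in X_0$, the points $hx$, $h\in F^+$, lie in distinct cells of
$\mathcal P$.

Given a linear order $\prec$ on $\mathcal P$ and any $x\in X$, let $m(x)$ be an
element $h\in F$ for which the cell of $hx$ is $\prec$-least, with ties broken
by a fixed enumeration of $F$. Then $m:X\to F$ is Borel. For $x\in X_0$, let
$m^+(x)$ be the unique $h\in F^+$ for which the cell of $hx$ is $\prec$-least.
If $\prec$ is chosen uniformly at random, then for each fixed $x\in X_0$ the
element $m^+(x)$ is uniformly distributed on $F^+$. So it lies outside $F^-$
with probability at most $\eta/2$. Averaging over $x$, we find an order $\prec$
for which
$$
B:=(X\setminus X_0)\cup\{x\in X_0\mid m^+(x)\notin F^-\}
$$
has measure less than $\eta$.

Let $x\notin B$ and $g\in D$. As $h$ runs through $F$, the product $hg$ runs
without repetition through $Fg$, which is a subset of $F^+$ containing
$m^+(x)$. Since $h(gx)=(hg)x$, it follows that $m(gx)g=m^+(x)$. The case $g=e$
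gives $m(x)=m^+(x)$, and therefore $m(gx)g=m(x)$. Thus $\phi:=-\chi\circ m$
satisfies (\ref{eigen}).
\end{proof}

\section{The averages $M_K$}

We identify functions on $\T$ with $1$-periodic functions on $\R$, so that
$M_Kf$ is a function on $\R$. We first transfer Lemma~\ref{thin_set} to the
circle.

\begin{prop}\label{one_stage}
Suppose that $K_1,\dots,K_J$ form an $(R,J)$-system for $\lambda$, and let
$r>0$. Then there is an open set $E\subset\T$ with $|E|\leq4(1+\log J)/J$ such
that
\begin{equation}
\max_{1\leq i\leq J}M_{K_i}1_E(x)\geq1-1/R\quad\text{for every }x\in[-r,r].
\label{large_everywhere}
\end{equation}
\end{prop}

\begin{proof}
Let $V$ be the set from Lemma~\ref{thin_set}, let $L$ be a period of $V$, and
put $K=\max_iK_i$. Let $P$ be the group of affine maps $x\mapsto ax+b$ with
$a>0$, let $\chi$ send such a map to $\log a$, and let $\mu$ be the restriction
of Lebesgue measure to $[-r,r]$, viewed as a measure on $\R$. Two distinct
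affine maps agree in at most one point, so the action of $P$ on $\R$ is
$\mu$-free. We apply Proposition~\ref{eigenfunction} to the finite set
$$
D:=\{x\mapsto\lambda_kx-j\mid k\leq K,\ j\in\Z,\ |j|\leq\lambda_Kr+1\},
$$
with $\eta$ so small that $\eta\sum_{k\leq K}\lambda_k<1/J$, and obtain $\phi$
and $B$. For $x\in[-r,r]$ and $k\leq K$, the fractional part $\{\lambda_kx\}$
equals $gx$ for some $g\in D$ with $\chi(g)=\log\lambda_k$. Hence
\begin{equation}
\phi(\{\lambda_kx\})=\phi(x)+\log\lambda_k
\quad\text{for }x\in[-r,r]\setminus B\text{ and }k\leq K.
\label{fractional_parts}
\end{equation}

For $\theta\in\R$ let
$$
E_\theta:=\{u\in[0,1)\mid\theta+\phi(u)\in V\},
$$
regarded as a subset of $\T$. By Fubini's theorem, the mean of $|E_\theta|$
over $\theta\in[0,L)$ is the density of $V$. Fix $\theta$ with
$|E_\theta|\leq3(1+\log J)/J$. Let $x\in[-r,r]\setminus B$, and put
$y=\theta+\phi(x)$. By (\ref{fractional_parts}), for $k\leq K$ the point
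$\lambda_kx$ lies in $E_\theta$ modulo $1$ if and only if
$y+\log\lambda_k\in V$. So (\ref{captured}) shows that
$M_{K_i}1_{E_\theta}(x)\geq1-1/R$ for some $i$.

It remains to take care of the points of $B':=B\cap[-r,r]$. Let $E'$ be the
image in $\T$ of $\bigcup_{k\leq K}\lambda_kB'$. Then
$|E'|\leq\eta\sum_{k\leq K}\lambda_k<1/J$, and $M_{K_1}1_{E'}=1$ on $B'$. Since
$|E_\theta\cup E'|<4(1+\log J)/J$, outer regularity gives an open set
$E\supset E_\theta\cup E'$ with the required properties.
\end{proof}

The measurable subsets of $\T$, taken modulo null sets, form a complete metric
space with distance $|E\,\triangle\,E'|$. The word \emph{residual} refers to
this space. The passage from (i) to (ii) below is the category argument of del
Junco and Rosenblatt \cite{dJR}.

\begin{prop}\label{sweeping}
Let $\cK$ be a set of positive integers which contains, for all $R,J\geq2$,
$(R,J)$-systems for $\lambda$ with $\min_iK_i$ arbitrarily large. Then the
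following hold, with all limits taken as $K\to\infty$ in $\cK$.
\begin{enumerate}
\item[(i)] For every $\varepsilon>0$ there is an open set $E\subset\T$ with
$|E|<\varepsilon$ such that $\limsup M_K1_E(x)=1$ for every $x\in\R$.
\item[(ii)] For a residual family of measurable sets $E\subset\T$ we have
$$
\limsup M_K1_E(x)=1\quad\text{and}\quad\liminf M_K1_E(x)=0
$$
for almost every $x\in\R$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $n\geq2$ choose $J_n\geq2$ with
$4(1+\log J_n)/J_n<2^{-n}\varepsilon$, and an $(n,J_n)$-system in $\cK$ whose
members are at least $n$. Proposition~\ref{one_stage} with $r=n$ gives an open
set $E_n$ with $|E_n|<2^{-n}\varepsilon$. Put $E=\bigcup_nE_n$. For every $x$
and every $n\geq\max(2,|x|)$ there is a $K\in\cK$ with $K\geq n$ and
$M_K1_E(x)\geq1-1/n$. This proves (i).

For a measurable set $E$ and $n\geq1$, let $X_n(E)$ be the set of $x\in\R$ such
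that $M_K1_E(x)>1-1/n$ for some $K\in\cK$ with $K\geq n$, and let
$$
\mathcal U_n:=\{E\mid |[-n,n]\setminus X_n(E)|<1/n\}.
$$
Adjoining to any set a small set as in (i) produces a member of
$\mathcal U_n$, so $\mathcal U_n$ is dense. To see that it is open, let
$E\in\mathcal U_n$. The defining inequality still holds if we only allow
$K\leq K'$ in the definition of $X_n(E)$, for some finite $K'$. Since
$\lambda_k\geq1$, the set of $x\in[-n,n]$ such that $\lambda_kx$ lies in
$E\,\triangle\,E'$ for some $k\leq K'$ has measure at most
$(2n+2)K'|E\,\triangle\,E'|$. Hence $E'\in\mathcal U_n$ when $E'$ is close
enough to $E$.

The sets $X_n(E)$ decrease with $n$. So if $E$ belongs to every
$\mathcal U_n$, then each $X_n(E)$ has full measure in $\R$, and
$\limsup M_K1_E=1$ almost everywhere. Taking complements is an isometry, so for
a residual family of sets $E$ this holds for both $E$ and $\T\setminus E$. This
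is (ii).
\end{proof}

\begin{theo}\label{main}
Let $1\leq\lambda_1\leq\lambda_2\leq\cdots$ be real numbers tending to infinity,
and suppose that $\dim\lambda=\infty$. Then for every $\varepsilon>0$ there is
an open set $E\subset\T$ with $|E|<\varepsilon$ such that
$$
\limsup_{K\to\infty}\frac1K\sum_{k=1}^K1_E(\lambda_kx)=1
\quad\text{for every }x\in\R.
$$
Moreover, for a residual family of measurable sets $E$ these averages have
upper limit $1$ and lower limit $0$ almost everywhere.

In particular, if $\lambda$ satisfies Khinchin's conjecture, even just for open
sets, then $\lambda_k\geq\exp(k^c)$ for some $c>0$ and all large $k$.
\end{theo}

\begin{proof}
By Proposition~\ref{many_windows}, the hypothesis of
Proposition~\ref{sweeping} holds with $\cK=\N^*$.
\end{proof}

\begin{remark}\label{optimal}
No value of $c$ works for all good sequences. By Marstrand's theorem, or by
Theorem~\ref{semigroups} below, the semigroup generated by $d$ primes satisfies
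Khinchin's conjecture, and its dimension is $d$. So the hypothesis
$\dim\lambda=\infty$ cannot be replaced by any finite lower bound.

On the other hand, finite dimension is only a necessary condition. The sequence
$\lambda_k=2^{2^k}$ has dimension zero, and it fails the conjecture because
ergodic averages along lacunary times are strongly sweeping out \cite{ABJ}. We
do not attempt to describe all good sequences of finite dimension.
\end{remark}

\section{Applications and examples}

Let $S$ be a subsemigroup of $\N^*$ containing an element greater than $1$. We
take for $\lambda$ the increasing enumeration of $S$, and write
$S_N:=S\cap[1,N]$ for real $N$. The \emph{rank} of $S$ is the largest number of
multiplicatively independent elements of $S$, possibly infinite. Let $G$ be the
subgroup of the multiplicative group $\Q_+^*$ generated by $S$.

We shall pass to an invertible action in the usual way. Let $\Sigma$ be the
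dual group of the discrete group $\Q$, with its Haar measure. Then $G$ acts on
$\Sigma$ by automorphisms, and the action is ergodic because every non-trivial
character has an infinite orbit. Restriction to $\Z$ is a measure preserving
map $\Sigma\to\T$ which intertwines multiplication by each $n\in S$. We also
note that $S_N$ and $nS_N$ are subsets of $S_{sN}$ of the same size when
$n\in S$ and $n\leq s$, so that
\begin{equation}
\#(nS_N\,\triangle\,S_N)\leq2(\#S_{sN}-\#S_N).
\label{almost_invariant}
\end{equation}

\subsection{Convergence along the whole semigroup}

The equivalence of (i) and (ii) in the next theorem is due to Quas and Wierdl
\cite{QW}, following \cite{Ma, Na}. We include the short proof that (i) implies
(ii) for completeness. The new assertions are that (iii) implies (i), and the
last sentence.

\begin{theo}\label{semigroups}
The following are equivalent.
\begin{enumerate}
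\item[(i)] $S$ has finite rank, that is, only finitely many primes divide
elements of $S$.
\item[(ii)] For every $f\in L^1(\T)$ and almost every $x$,
$$
\lim_{N\to\infty}\frac1{\#S_N}\sum_{n\in S_N}f(nx)=\int_\T f.
$$
\item[(iii)] For every open set $E\subset\T$, the averages of $1_E$ in
\textup{(ii)} converge almost everywhere.
\end{enumerate}
If $S$ has infinite rank, then both conclusions of Theorem~\ref{main} hold for
$S$.
\end{theo}

The proof rests on the following count.

\begin{lemma}\label{counting}
The dimension of $S$ equals its rank. If the rank $d$ is finite, then only
finitely many primes divide elements of $S$, we have $G\cong\Z^d$, and as
$N\to\infty$
\begin{enumerate}
\item[(a)] $S_N$ lies in a cube in $G$ which is centred at the identity and has
$O(\#S_N)$ elements;
\item[(b)] $\#S_{sN}-\#S_N=o(\#S_N)$ for every $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $s_1,\dots,s_d\in S$ are multiplicatively independent. The
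products $\prod_is_i^{m_i}$ with $1\leq m_i\leq(\log N)/(d\log s_i)$ are
distinct elements of $S_N$. Hence
\begin{equation}
\#S_N\geq c(\log N)^d
\label{lower_count}
\end{equation}
for some $c>0$ and all large $N$. By (\ref{def_of_dim}), the dimension is at
least the rank.

Now let the rank be $d<\infty$. Every element of $S$ has a positive power in
the group generated by $s_1,\dots,s_d$. So only the primes dividing
$s_1\cdots s_d$ divide elements of $S$, and $G$ is free abelian of rank $d$.
The function $g\mapsto\sum_p|\operatorname{ord}_p(g)|\log p$ extends to a norm
on $G\otimes\R\cong\R^d$, and it equals $\log n$ at $n\in S$. Thus, in
coordinates given by a basis of $G$, the set $S_N$ lies in a centred cube of
side $O(\log N)$. Together with (\ref{lower_count}) this proves (a) and shows
that the dimension is $d$.

The elements of $S_{sN}\setminus S_N$ also lie in a cube of side $O(\log N)$.
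If we fix all their coordinates but the first, then the condition $N<n\leq sN$
leaves a bounded number of choices, because the first basis element of $G$ has
non-zero logarithm. So there are $O((\log N)^{d-1})$ such elements, and (b)
follows from (\ref{lower_count}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{semigroups}]
Suppose that $S$ has finite rank $d$. Wiener's maximal theorem \cite{Wi} says
that the maximal function of the averages over centred cubes, for a measure
preserving action of $\Z^d$, is of weak type $(1,1)$. Applying it to the action
of $G$ on $\Sigma$ and using Lemma~\ref{counting}~(a), we see that
$f\mapsto\sup_K|M_Kf|$ is of weak type $(1,1)$ on $\T$. Fix $s\in S$ with
$s>1$. If $f(x)=h(x)-h(sx)$ with $h$ bounded, then $M_Kf\to0$ by
(\ref{almost_invariant}) and Lemma~\ref{counting}~(b). These functions and the
constants span a dense subspace of $L^1(\T)$, because multiplication by $s$ is
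ergodic. Hence (i) implies (ii), and (ii) clearly implies (iii).

If $S$ has infinite rank, then it has infinite dimension by
Lemma~\ref{counting}, and Theorem~\ref{main} applies. Let $E$ be an open set
with $|E|<1$ and $\limsup M_K1_E=1$ everywhere. Since $\int_\T M_K1_E=|E|$ for
all $K$, dominated convergence shows that $M_K1_E$ cannot converge almost
everywhere. So (iii) fails.
\end{proof}

\begin{example}
Khinchin's conjecture fails for the semigroup generated by any infinite set of
primes, however sparse. It also fails for the semigroups generated by the
factorials and by the Fermat numbers. Beyond semigroups, Theorem~\ref{main}
applies to every set of integers with more than $(\log N)^{\omega(N)}$ elements
up to $N$ for infinitely many $N$, where $\omega(N)\to\infty$. Among real
sequences it applies to $\lambda_k=k^\alpha$ and
$\lambda_k=\exp((\log k)^\alpha)$ for all $\alpha>0$, and to
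$\lambda_k=\exp\exp\sqrt{\log k}$.
\end{example}

\begin{remark}
The proof is quantitative in the rank. Suppose that $S$ has rank $d$ with
$5\leq d<\infty$, and put $J=\lfloor(d-1)/2\rfloor$.
Propositions~\ref{many_windows} and \ref{one_stage} with $R=2$ give a set $E$
with $|E|\leq4(1+\log J)/J$ such that $\sup_KM_K1_E\geq1/2$ on all of $\T$.
Hence, for $1\leq p<\infty$, the weak type $(p,p)$ constant of the maximal
operator is at least $c(d/\log d)^{1/p}$, with $c>0$ absolute. In contrast with
the case of cubes \cite{Bo2}, there is no bound independent of the dimension
for any finite $p$.
\end{remark}

\subsection{Convergence along a subsequence}

When the rank is infinite, one may still hope for convergence along a sparse
sequence of values of $N$. Here too the answer is a dichotomy.

\begin{prop}\label{subsequences}
Suppose that
\begin{equation}
\liminf_{N\to\infty}\frac{\#S_{sN}}{\#S_N}=1\quad\text{for every }s\in S.
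\label{slow_somewhere}
\end{equation}
Then there is an infinite set $\cK\subset\N^*$ such that $M_Kf\to\int_\T f$
almost everywhere along $\cK$, for every $f\in L^1(\T)$. If
\textup{(\ref{slow_somewhere})} fails, then both conclusions of
Proposition~\ref{sweeping} hold for every infinite set $\cK\subset\N^*$.
\end{prop}

\begin{proof}
Suppose that (\ref{slow_somewhere}) holds, and choose $N_j\to\infty$ with
$\#S_{\lambda_jN_j}\leq(1+1/j)\#S_{N_j}$. By (\ref{almost_invariant}) we have
$\#(nS_{N_j}\,\triangle\,S_{N_j})=o(\#S_{N_j})$ for every $n\in S$. The
elements of $G$ with this property form a subgroup, so $(S_{N_j})$ is a
F\o lner sequence in $G$. Lindenstrauss \cite{Li} proved that every F\o lner
sequence in a countable amenable group has a tempered subsequence, and that the
pointwise ergodic theorem in $L^1$ holds along tempered F\o lner sequences.
Applying this to the ergodic action of $G$ on $\Sigma$ gives the first
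assertion.

If (\ref{slow_somewhere}) fails, there are $s>1$, $\beta>1$ and $N_0$ such that
$\#S_{sN}\geq\beta\,\#S_N$ for all $N\geq N_0$. Given $R$, choose an integer
$h\geq1$ with $\beta^h\geq R$, and put $l=h\log s$. If
$\lambda_K\geq s^hN_0$, then at most $K/R$ terms of $\lambda$ are less than or
equal to $\lambda_K/s^h$. All the other terms with $k\leq K$ satisfy
$$
al\leq\log\lambda_k<(a+2)l,\quad\text{where }
a=\lfloor(\log\lambda_K)/l\rfloor-1.
$$
The integer $a$ tends to infinity with $K$, while $l$ is fixed. So every
infinite set $\cK$ contains $(R,J)$-systems with arbitrarily large members, for
every $J$, and Proposition~\ref{sweeping} applies.
\end{proof}

The second alternative forces $\#S_N\geq N^c$ for some $c>0$ and all large $N$.
Thus a semigroup of infinite rank with $\#S_N=N^{o(1)}$ fails Khinchin's
conjecture, but satisfies it along a subsequence which does not depend on the
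function.

\subsection{Other actions of $\N^*$}

For integer multipliers, the almost everywhere version of Theorem~\ref{main}
uses nothing about the circle except freeness.

\begin{prop}\label{free_actions}
Let $(T_n)$ be a $\mu$-free action of $\N^*$ by Borel maps of a separable metric
space $X$ with a Borel probability measure $\mu$. Let $\lambda$ be an
increasing sequence of positive integers with $\dim\lambda=\infty$. Then for
every $\varepsilon>0$ there is a Borel set $E$ with $\mu(E)<\varepsilon$ such
that
$$
\limsup_{K\to\infty}\frac1K\sum_{k=1}^K1_E(T_{\lambda_k}x)=1
\quad\text{for almost every }x\in X.
$$
\end{prop}

\begin{proof}
For $n\geq2$ choose $J\geq2$ with $3(1+\log J)/J<2^{-n}\varepsilon$. By
Proposition~\ref{many_windows} there is an $(n,J)$-system $K_1,\dots,K_J$ with
all $K_i\geq n$. Let $V$ be given by Lemma~\ref{thin_set}. We apply
Proposition~\ref{eigenfunction} with $P=\N^*$, $\chi=\log$,
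$D=\{\lambda_k\mid k\leq\max_iK_i\}$ and $\eta=2^{-n}$, and obtain a function
$\phi$ and a set $B_n$. By Fubini's theorem there is a $\theta$ for which
$E_n:=\{x\mid\theta+\phi(x)\in V\}$ has measure less than $2^{-n}\varepsilon$.
By (\ref{eigen}) and (\ref{captured}), for each $x\notin B_n$ there is an $i$
such that $T_{\lambda_k}x\in E_n$ for at least $(1-1/n)K_i$ of the indices
$k\leq K_i$. Almost every $x$ lies in only finitely many of the sets $B_n$, so
$E=\bigcup_nE_n$ has the required property.
\end{proof}

\begin{cor}
Let $\Gamma$ be a non-trivial compact connected metrisable abelian group,
written additively. The averages $(\#S_N)^{-1}\sum_{n\in S_N}1_E(nx)$ converge
almost everywhere to the Haar measure of $E$, for every Borel set
$E\subset\Gamma$, if and only if $S$ has finite rank.
\end{cor}

\begin{proof}
The dual of $\Gamma$ is torsion-free, so each map $x\mapsto nx$ with $n\in\N^*$
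is surjective and preserves Haar measure. Its kernel is a proper closed
subgroup of a connected group, and hence is null. Thus the action of $\N^*$ is
free, and Proposition~\ref{free_actions} with Lemma~\ref{counting} gives the
failure in infinite rank. For $s>1$, every non-trivial character has an
infinite orbit under multiplication by $s$, so this map is ergodic. The proof
that (i) implies (ii) in Theorem~\ref{semigroups} therefore applies with $\T$
replaced by $\Gamma$, and $\Sigma$ by the dual of the discrete group
$\widehat\Gamma\otimes\Q$.
\end{proof}

\end{document}
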